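# The Montgomery–Zippin theorem for locally Roelcke precompact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed transitive groups of homeomorphisms of a connected manifold are locally Roelcke precompact. They are exactly the groups admitting a continuous open homomorphism, with Lie kernel, to the homeomorphism group of a one-dimensional manifold with finitely many components. Such a group is Roelcke precompact precisely when the kernel is compact. In particular, no Roelcke precompact group acts 2-transitively on a connected manifold of dimension at least two.

**Contents**

1. Boundedness properties of transformation groups
2. Microscopic structure
3. Global structure

## 1. Boundedness properties of transformation groups

A subset $P$ of a topological group $G$ is *Roelcke precompact* if, for every open $V\ni1$, there is a finite set $F$ with $P\subseteq VFV$. The group is *Roelcke precompact* if this holds for $P=G$, and *locally Roelcke precompact* if it holds for some neighbourhood of $1$. These classes extend the compact and the locally compact groups. The first contains $S_\infty$, the unitary group of $\ell_2$ and ${\rm Homeo}(S^1)$, while the second also contains the isometry group of the Urysohn space (see [4, 17, 18, 20]).

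We ask how much of the theory of locally compact transformation groups survives in this generality. The model is the following solution of Hilbert's fifth problem for transitive actions, due to D. Montgomery and L. Zippin [14, §6.3] (see also [1]).

**Theorem 1.1.** *Suppose a locally compact Polish group acts continuously, faithfully and transitively on a connected, locally connected, locally compact metrisable space of finite dimension. Then it is a Lie group.*

Much less has been known beyond local compactness. C. Rosendal [18] recorded V. Uspenskiĭ's problem of whether ${\rm Homeo}(S^2)$ is Roelcke precompact. The published version of [18] contains the negative answer, by M. Culler and Rosendal, for full homeomorphism groups in dimension at least two. J. de la Nuez González [6] then showed that a Roelcke precompact group of homeomorphisms of a compact surface cannot be $k$-transitive, where $k\leq4$ depends on the surface. He asked whether his values of $k$ are optimal, which transitive groups occur on the torus, and what happens in higher dimensions.

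Our main result describes all the closed transitive groups, in every dimension. Manifolds are topological, Hausdorff, second countable and without boundary, and homeomorphism groups carry the compact-open topology. Lie groups may be disconnected. We write $[Y]^r$ for the space of $r$-element subsets of $Y$.

**Theorem 1.2.** *Let $M$ be a connected $d$-manifold and $G\leq{\rm Homeo}(M)$ a closed transitive subgroup. The following are equivalent.*

1. *$G$ is locally Roelcke precompact.*
2. *There are a possibly empty $1$-manifold $Y$, with at most $d$ components, and a continuous open homomorphism $\pi\colon G\to{\rm Homeo}(Y)$ whose kernel is a Lie group.*

*In this case, $G$ is Roelcke precompact if and only if $\ker\pi$ is compact. Moreover, $Y$ and $\pi$ can be chosen so that there is a continuous, open, equivariant map $\Sigma\colon M\to[Y]^r$, where $r\leq d$, and $r=0$ only if $Y=\emptyset$.*

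So, up to finite index, $G$ is an extension of ${\rm Homeo}_+(S^1)^k\times{\rm Homeo}_+(\mathbb R)^l$ by a Lie group. Besides product actions, examples include the group of lifts of circle homeomorphisms acting on $\mathbb R$, where the kernel is $\mathbb Z$, and ${\rm Homeo}(S^1)$ acting on the Möbius band $[S^1]^2$.

**Corollary 1.3.** *Let $G\leq{\rm Homeo}(M)$ be closed, transitive and locally Roelcke precompact, where $M$ is a connected manifold. Then $G$ is a Lie group in each of the following cases.*

1. *$\dim M\geq2$ and $G$ is $2$-transitive.*
2. *$M$ is compact and its first Betti number is $0$.*

**Corollary 1.4.** *Suppose a Roelcke precompact group acts continuously and transitively on a connected manifold $M$. If $\dim M\geq2$, the action is not $2$-transitive. If $M$ is compact, it is a homogeneous space of a compact Lie group.*

The proof starts from an estimate that does not need transitivity.

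**Theorem 1.5.** *Let a locally Roelcke precompact Polish group act continuously on a $d$-manifold $M$. Fix a Roelcke precompact subset $P$, a compact set $A\subseteq M$ and $f\in C_0(M)$. Then there is $C$ such that, for all $g_1,\dots,g_n\in P$, at most $Cn^d$ sets $I\subseteq\{1,\dots,n\}$ admit a point $y\in A$ with $f(g_ay)\geq1$ for $a\in I$ and $f(g_ay)\leq0$ for $a\notin I$.*

This is a tameness, or NIP, property of the action (cf. [12]). It bounds the number $r$ of independent linear orders that the action can produce. Taking $r$ maximal, we find $r$ local coordinates whose orders are preserved by a neighbourhood of $1$, and these give rise to $Y$.

Several of the ideas have earlier sources. Counting sign patterns by Mayer–Vietoris is standard in tame geometry, see S. Basu [2], and persistent versions of the Mayer–Vietoris inequality appear in [5]. The number $r$ is an analogue of the op-dimension of V. Guingona and C. D. Hill [10]. The idea that its maximality should produce linear orders is taken from P. Simon's work on NIP theories [19], although our argument is topological. The use of Ehrenfeucht–Mostowski models to map ${\rm Aut}(\mathbb Q,<)$ into Roelcke precompact groups is due to I. Ben Yaacov and is presented by T. Ibarlucía [13]. The role of Grothendieck's double limit criterion for these groups was developed in [3]. Finally, on the circle, J. Giblin and V. Markovic [8] classified the closed transitive groups containing a non-constant path.

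Sections 1.1–1.3 contain the preliminaries, the proof of Theorem 1.5 and the definition of $r$. The invariant coordinates are constructed in Section 2. In Sections 3.1–3.3 we build $Y$ and $\Sigma$, and in Sections 3.4 and 3.5 we study the kernel and finish the proofs.

### 1.1. Bounded sets and completions

Throughout Section 1, $G$ is a locally Roelcke precompact Polish group acting continuously on a $d$-manifold $M$, with $d\geq1$. Let $M^+=M\cup\{\infty\}$ be the one-point compactification, in which $\infty$ is isolated if $M$ is compact. We fix a metric $\rho$ on $M^+$ and also write $\rho$ for the supremum distance between maps. This distance induces the topology of ${\rm Homeo}(M)$.

By J. Zielinski [20], $G$ has a compatible right-invariant metric $D$ whose bounded sets are exactly the Roelcke precompact sets. We call these sets *bounded*. They are closed under products and inverses.

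Let $\widehat G$ be the completion of $(G,D)$, on which $G$ acts isometrically on the right. A $D$-Cauchy sequence converges uniformly on every compact metric $G$-space. So each $a\in\widehat G$ defines a continuous surjection of $M^+$ fixing $\infty$. Being a uniform limit of homeomorphisms, it has connected fibres over the points of $M$.

The following is a local form of an argument from [18].

**Lemma 1.6.** *Let $P\subseteq G$ be bounded.*

(a) *For every finite $C\subseteq G$ and $\delta>0$, there is a finite $F\subseteq G$ such that each $b\in P$ admits $h\in G$ with $D(bh,F)<\delta$ and $D(ch,c)<\delta$ for all $c\in C$.*

(b) *$P^k$ is totally bounded for the écart $\inf_h\max_iD(g_ih,g_i')$. In particular, every sequence in $P$ has a subsequence $(g_n)$ for which there are $h_n$ making both $(h_n)$ and $(g_nh_n)$ Cauchy.*

*Proof.* (a) Take a symmetric open $V\ni1$ with $D(cv,c)<\delta$ for $v\in V$ and $c\in C\cup\{1\}$, and a finite $F$ with $P\subseteq VFV$. If $b=vfw$, let $h=w^{-1}$.

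(b) By induction on $k$, for every $\delta>0$ there is a finite $C$ such that each tuple $(1,g_1,\dots,g_k)$, with $g_i\in P$, has a right translate whose entries are within $\delta$ of $C$. For the inductive step, note that the translating elements $h$ lie in a bounded set, and apply (a) to the elements $g_{k+1}h$. For the last statement, choose a subsequence of the pairs $(1,g_n)$ with summable consecutive distances. ∎

We shall often use E. Effros' theorem [7] in the following form. Suppose a Polish group acts continuously on a Polish space, and $Vz$ is somewhere dense for every point $z$ and open $V\ni1$. Then all orbits are non-meagre, hence open, and all maps $g\mapsto gz$ are open. This applies in particular to transitive actions.

### 1.2. Sign patterns

A family $\mathcal F\subseteq C(M^+)$ is *controlled* if it lies in the uniform closure of $\{f\circ g\mid f\in E,\ g\in P\}$ for some finite $E\subseteq C(M^+)$ and bounded $P$. A *sign pattern* of $f_1,\dots,f_n$ on a set $A$ is a set $I$ of indices such that, for some $y\in A$, we have $f_a(y)\geq1$ for $a\in I$ and $f_a(y)\leq0$ for $a\notin I$.

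Controlled families are stable under finite unions and affine changes of the values. So $0$ and $1$ can always be replaced by any two fixed thresholds. The next result includes Theorem 1.5.

**Proposition 1.7.** *Let $\mathcal F$ be controlled and $A\subseteq M$ compact.*

(a) *Any $n$ members of $\mathcal F$ have $O(n^d)$ sign patterns on $A$ and $O(n^{d+1})$ sign patterns on $M^+$.*

(b) *There is $n$ such that, for any points $y_1,\dots,y_n$, there is a set $I$ of indices for which no $f\in\mathcal F$ satisfies $f(y_a)\geq1$ for $a\in I$ and $f(y_a)\leq0$ for $a\notin I$.*

*Proof.* After approximating and changing thresholds, we may take the functions to be $f_a\circ g_a$ with $f_a\in E$ and $g_a\in P$. We may also assume that $A$ lies in a chart $\mathbb R^d\subseteq M$. Fix a continuous $\chi\colon M^+\to[0,1]$, compactly supported in the chart and equal to $1$ on $A$. For $0<\tau<\frac12$, put
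$$u_a=\min(\chi,f_a\circ g_a),\qquad Z_a(\tau)=\{|u_a-\tfrac12|<\tau\},$$
and let $Z_S(\tau)=\bigcap_{a\in S}Z_a(\tau)$ and $Z(\tau)=\bigcup_aZ_a(\tau)$. Homology is taken over $\mathbb Z/2$.

**Claim.** *For fixed $\tau<\tau'$, the maps $H_*(Z_S(\tau))\to H_*(Z_S(\tau'))$, for $1\leq|S|\leq d$, have uniformly bounded rank.*

To see this, let $\delta=(\tau'-\tau)/3$ and apply Lemma 1.6(b) to the tuples $(1,(g_a)_{a\in S})$. We obtain a finite list of tuples $(u_a')$, of the same form, such that for some $h\in G$ the tuple $(u_a\circ h)_{a\in S}$ is within $\delta$ of a member of the list. With the evident notation,
$$Z_S(\tau)\subseteq hZ'_S(\tau+\delta)\subseteq hZ'_S(\tau+2\delta)\subseteq Z_S(\tau').$$
A compact polyhedron fits between $Z'_S(\tau+\delta)$ and $Z'_S(\tau+2\delta)$, and the claim follows.

Fix $0<\tau_0<\dots<\tau_d<\frac12$. The Mayer–Vietoris spectral sequence gives a filtration of $H_{d-1}(Z(\tau))$, natural in $\tau$. Its $d$ graded pieces are subquotients of
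$$\bigoplus_{|S|=p+1}H_{d-1-p}(Z_S(\tau)),\qquad 0\leq p<d.$$
By the claim, passing from $\tau_j$ to $\tau_{j+1}$ has rank $O(n^d)$ on each piece. So each passage lowers the filtration degree on a subspace of codimension $O(n^d)$. It follows that $H_{d-1}(Z(\tau_0))\to H_{d-1}(Z(\tau_d))$ has rank $O(n^d)$.

Choose compact polyhedra $X,X'$ with
$$\bigcup_a\{u_a=\tfrac12\}\subseteq X\subseteq Z(\tau_0),\qquad Z(\tau_d)\subseteq X'\subseteq\bigcup_a\{0<u_a<1\}.$$
By Alexander duality, $\tilde H^0(\mathbb R^d\setminus X)\to\tilde H^0(\mathbb R^d\setminus X')$ has rank $O(n^d)$. Points of $A$ witnessing distinct sign patterns lie outside $X'$ and in distinct components of $\mathbb R^d\setminus X$. This proves the first bound.

For the second, take $A$ so large that no $f\in E$ assumes both a value $\leq0$ and a value $\geq1$ outside $A$. The points $y$ with all $g_ay\notin A$ give at most one pattern. If $g_by\in A$, the pattern of $y$ is a pattern on $A$ of the functions $f_a\circ g_ag_b^{-1}$. Summing over $b$ gives the bound.

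If (b) failed, then indexing the points by the subsets of $\{1,\dots,m\}$ would give $m$ functions with $2^m$ sign patterns, for every $m$. ∎

### 1.3. The rank

A *ladder* of depth $k$ and length $n$ is an array of functions $(f_{i,a})_{i\leq k,\,a\leq n}$ such that each $\eta\in\{0,\dots,n\}^k$ has a *witness* $y\in M^+$, meaning that
$$f_{i,a}(y)\leq0\ \text{ for }a\leq\eta_i,\qquad f_{i,a}(y)\geq1\ \text{ for }a>\eta_i.$$
The *rank* $r$ is the largest $k\geq0$ such that some controlled family contains ladders of depth $k$ and all lengths. It is finite by Proposition 1.7. Allowing each row to have its own fixed thresholds, or to be reversed, does not change $r$.

Let $B={\rm Aut}(\mathbb Q,<)^r$, acting coordinatewise on $\mathbb R^r$, and let $\mathbb I=\mathbb R\setminus\mathbb Q$. The action on $\mathbb I^r$ is continuous and transitive. If $t\in\mathbb I^r$ and each $\beta_i$ is supported in a short enough interval around $t_i$, then $\beta$ is close to $1$.

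**Proposition 1.8.** *Suppose $r\geq1$. There are a continuous homomorphism $B\to G$, a point $e\in\widehat G$ fixed by $B$, and a controlled family $(f_{i,q})_{i\leq r,\,q\in\mathbb Q}$ satisfying $f_{i,\beta_iq}(\beta y)=f_{i,q}(y)$, such that for every $t\in\mathbb I^r$ the set*
$$X_t=\{y\in M^+\mid f_{i,q}(y)\leq0\text{ whenever }q<t_i,\text{ and }f_{i,q}(y)\geq1\text{ whenever }q>t_i\}$$
*is non-empty.*

*Proof.* By approximating and passing to subarrays, we find $f_1,\dots,f_r$ and ladders $(f_i\circ g_{i,a})$ of every length, with all $g_{i,a}$ in a fixed ball. Let $\Pi_n\subseteq G^{rn}$ be the set of all arrays that give such a ladder of length $n$. It is invariant under right translation.

Fix a countable dense subgroup $G_0$. Regard the group $G$ as a first order structure with constants for $G_0$, the relations $\Pi_n$, the relations $D(g,h)<q$ for rational $q$, and Skolem functions. Apply the Ehrenfeucht–Mostowski theorem [11] to the columns of our arrays, with index order the sum of $r$ copies of $\mathbb Q$, and take the $i$th entries along the $i$th copy. This gives a countable elementarily equivalent structure with elements $g_{i,q}$ in the fixed ball, all of whose increasing finite subarrays satisfy the relations $\Pi_n$. The group $B$ acts on it by automorphisms, with open stabilisers, and $\beta g_{i,q}=g_{i,\beta_iq}$.

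Let $\Gamma\supseteq G_0$ be the subgroup of elements at finite distance from $1$, with the induced real-valued écart $D$. We identify its completion with $\widehat G$.

Say that $h\in\Gamma$ *meets* $(a,c,\epsilon)\in\Gamma\times G_0\times\mathbb R_{>0}$ if $D(ah,c)<\epsilon$. Suppose $h$ meets finitely many triples. The instances of Lemma 1.6(a) with $C,F\subseteq G_0$ are first order. So, for any $b\in\Gamma$ and $\delta>0$, some $hh'$ meets the same triples and also one of the form $(b,c,\delta)$. Moreover, for any $c\in G_0$, the element $h$ itself meets $(ch^{-1},c,\delta)$. We can therefore construct a sequence of triples, any finitely many of which are met simultaneously, in which every $a\in\Gamma$ and every $c\in G_0$ occurs with arbitrarily small $\epsilon$.

Let $\theta(a)\in\widehat G$ be the limit, as $\epsilon\to0$, of the elements $c$ paired with $a$. Then $\theta$ is isometric with dense image. For each finite tuple $\bar a$ in $\Gamma$, there are tuples in $G_0$ arbitrarily close both to $\theta(\bar a)$ and to a right translate of $\bar a$.

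If $\bar ah$ is close to a tuple $\bar c$ in $G_0$, then so is $(\beta\bar a)(\beta h)$. By elementarity, $\theta(\beta\bar a)$ is therefore in the closure of $\theta(\bar a)G$. The right translations form a Polish, hence closed, subgroup of ${\rm Isom}(\widehat G)$. So there is a unique $\tilde\beta\in G$ with $\theta(\beta a)=\theta(a)\tilde\beta^{-1}$ for all $a$, and $\beta\mapsto\tilde\beta$ is a continuous homomorphism.

Set $e=\theta(1)$ and $f_{i,q}=f_i\circ\theta(g_{i,q})$. By elementarity again, $\theta$ maps the increasing subarrays into the closures of the $\Pi_n$. As $M^+$ is compact, these give ladders and $X_t\neq\emptyset$. ∎

## 2. Microscopic structure

From now on, $M$ is connected and $G\leq{\rm Homeo}(M)$ is closed, transitive and locally Roelcke precompact. In this section we assume that $r\geq1$ and fix the objects of Proposition 1.8.

### 2.1. Coordinates

A *box* is a product of compact intervals, possibly degenerate.

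**Lemma 2.1.** *There are a connected open $B$-invariant set $\Omega\subseteq M$, a continuous equivariant map $\varphi\colon\Omega\to\mathbb R^r$, and a continuous invariant function $\lambda<\frac13$ on $\Omega$ with the following properties, where $K_c=\{\lambda\leq c\}$.*

(a) *For $y\in\Omega$ and all but finitely many $q$, we have $f_{i,q}(y)<\frac13$ if $q<\varphi_i(y)$, and $f_{i,q}(y)>\frac23$ if $q>\varphi_i(y)$.*

(b) *For $c<\frac13$, the map $\varphi$ is proper on $K_c$.*

(c) *There is a continuous equivariant map $u\mapsto x_u$ from $\mathbb I^r$ to $K_0$ with $\varphi(x_u)=u$.*

(d) *For each $c<\frac13$ there is $c'<\frac13$ such that, for every box $Q$, the set $K_c\cap\varphi^{-1}(Q)$ lies in a continuum contained in $K_{c'}\cap\varphi^{-1}(Q)$.*

*Proof.* Suppose $q\mapsto f_{i,q}(y)$ crosses a given interval $2n$ times. Then the $B$-translates of $y$ realise all $2^n$ sign patterns of $f_{i,1},\dots,f_{i,n}$ for the corresponding thresholds. By Proposition 1.7, the number of crossings of any interval of length $\epsilon$ is therefore bounded independently of $y$. In particular, $q\mapsto f_{i,q}(y)$ has one-sided limits at every real number.

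Let $\Omega^*$ be the set of $y\in M^+$ such that, for some $c<\frac13$ and every $i$, we have $f_{i,q}(y)\leq c$ on some open interval of $q$ and $f_{i,q}(y)\geq1-c$ on a later one. It is invariant and does not contain the fixed point $\infty$.

It is also open. Indeed, take $c<c'<c''<\frac13$. For $y'$ near $y$, we have $f_{i,q}(y')\leq c'$ at any prescribed finite set of $q$ in the first interval. If this set is large, the crossing bound gives $f_{i,q}(y')\leq c''$ throughout the interval between some two of its points. The later interval is treated in the same way.

Let $y\in\Omega^*$ and let $\ell(s)$ be the left limit of $f_{i,q}(y)$ at $s$. The function $\ell$ cannot be non-constant on each of two disjoint open intervals. For otherwise each of the two contains two subintervals on which the values $f_{i,q}(y)$ are separated by a gap. Moving $y$ by elements of $B$ supported on these two intervals, and by the other $r-1$ factors of $B$, would produce ladders of depth $r+1$ and all lengths.

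Hence $\ell$ is a constant $a_i(y)<\frac13$ to the left of a point $\varphi_i(y)$, and a constant $b_i(y)>\frac23$ to its right. By the crossing bound, the number of $q$ at which $f_{i,q}(y)$ differs from this step function by more than $\epsilon$ is bounded independently of $y$. This gives (a).

The last property passes to limits. So, if $y_n\to y$ in $M^+$ and the data $(\varphi,a,b)(y_n)$ converge in the extended reals, the limiting step functions give the one-sided limits at $y$. It follows that $\varphi,a,b$ are continuous on $\Omega^*$ and that (b) holds, on $\Omega^*$ and on each of its components, with $\lambda=\max_i\max(a_i,1-b_i)$.

Fix $t\in\mathbb I^r$. Its stabiliser $B_t\cong{\rm Aut}(\mathbb Q,<)^{2r}$ fixes a point in every non-empty compact space on which it acts continuously, by V. Pestov's theorem [16]. Let $x_t\in X_t$ be such a point and put $x_{\beta t}=\beta x_t$. This map is continuous because $\beta\mapsto\beta t$ is open.

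Let $\Omega$ be the component of $x_t$ in $\Omega^*$. It is $B_t$-invariant, and $B_t$ moves any $x_u$ arbitrarily close to $x_t$. So all $x_u$ lie in $\Omega$, which is thus $B$-invariant. This proves (c).

For (d), choose a continuum $C\subseteq\Omega$ containing the compact set $K_c\cap\varphi^{-1}([0,1]^r)$, and $c'$ with $C\subseteq K_{c'}$. Take $\beta_n$ such that $\beta_n[0,1]^r\supseteq Q$ and $\beta_n\varphi(C)$ is within $1/n$ of $Q$. Any Hausdorff limit point of $(\beta_nC)$ is as required. ∎

The points $x_u$, for $u\in[0,1]^r\cap\mathbb I^r$, lie in a compact subset of $M$ and witness ladders of depth $r$ and all lengths. So $r\leq d$ by Proposition 1.7.

We say that functions $\xi_1,\dots,\xi_k$ have an *$N$-grid* in a set $Z$ if there are points $y_\eta\in Z$, for $\eta\in\{1,\dots,N\}^k$, such that $\xi_j(y_\eta)<\xi_j(y_{\eta'})$ whenever $\eta_j<\eta'_j$.

**Lemma 2.2.** *Given a controlled family $\mathcal F$ and a bounded set $P$, there is $N$ such that the following holds for every $I\subseteq\{1,\dots,r\}$, $u\in\mathbb I^I$ and $Z=\{y\in\Omega\mid\varphi_j(y)=u_j\text{ for }j\in I\}$.*

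(a) *No ladder in $\mathcal F$ of depth $r-|I|+1$ and length $N$ has a full set of witnesses in $Z$.*

(b) *For $g\in P$ and $i\leq r$, the functions $(\varphi_j)_{j\notin I}$ and $\varphi_i\circ g$ have no $N$-grid in $Z\cap g^{-1}\Omega$.*

*Proof.* (a) Move the finitely many witnesses by elements of $B$ so close to $1$ that the relevant values change by less than $\frac13$. In this way each $\varphi_j$, $j\in I$, can be given $N+1$ different values, independently of the others. By Lemma 2.1(a), suitable functions $f_{j,q}$ then supply $|I|$ further rows. We get a ladder of depth $r+1$ and length $N$, with thresholds $\frac13$ and $\frac23$, in a fixed controlled family. So $N$ is bounded.

(b) By Lemma 2.1(a), a grid yields a ladder as in (a) among the functions $f_{j,q}$ and $f_{i,q}\circ g$. ∎

Write $K=K_{1/4}$. Taking $I=\{1,\dots,r\}$, we see that $\varphi\circ g$ assumes only finitely many values on a fibre of $\varphi$ over $\mathbb I^r$. By Lemma 2.1(b) and (d), we obtain the following for each box $Q$.

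$(*)$ *If $g$ is close enough to $1$ and $u\in Q\cap\mathbb I^r$, then $\varphi\circ g$ is constant on $K\cap\varphi^{-1}(u)$. Hence $\varphi(gy)\to\varphi(gx_u)$ when $y\in K$ and $\varphi(y)\to u$.*

### 2.2. Crossings

We aim to show that elements near $1$ never reverse the order given by $\varphi_i$. By symmetry, it suffices to treat $i=1$. The first step is to exclude reversals that persist as the other coordinates vary.

Fix $t=(t_1,t')\in\mathbb I\times\mathbb I^{r-1}$ and $x=x_t$, and write $\varphi=(\varphi_1,\varphi')$. A *level* is a point of $t'+\mathbb Z^{r-1}$. An *$N$-block* is a set of levels $S_2\times\dots\times S_r$ with all $|S_j|=N$, which is a single point if $r=1$. We use the supremum norm on $\mathbb R^{r-1}$. By the product Ramsey theorem, any colouring of a sufficiently large block by a fixed number of colours is constant on an $N$-block.

**Lemma 2.3.** *There is $N$ such that, for every compact $A\subseteq\Omega$ and all $g$ close enough to $1$, there are no $N$-block $S$ and points $y_s,z_s\in A$, $s\in S$, with $\varphi'(y_s)$ and $\varphi'(z_s)$ within $\frac14$ of $s$ and*
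$$\max_s\varphi_1(y_s)<\min_s\varphi_1(z_s),\qquad\max_s\varphi_1(gz_s)<\min_s\varphi_1(gy_s).$$

*Proof.* Suppose such points are given. Pick irrationals $u_1<u_2<u_3$ in the first gap and $v_1<v_2$ in the second. Let $|\varphi_1|\leq b$ on $A$.

By Lemma 2.1, there are continua $C_s$ on which $\varphi'$ is within $\frac14$ of $s$ and which contain $y_s$, $z_s$, a point with $\varphi_1<-b-1$ and a point with $\varphi_1>b+1$. These, and all the continua used below, lie in compact subsets of $\Omega$ determined by $A$. We take $g$ so close to $1$ that $g^{\pm1}$ maps these sets into $\Omega$ and changes $\varphi$ on them by less than $\frac18$.

The plane continuum $E_s=(\varphi_1,\varphi_1\circ g)(C_s)$ meets all four open quadrants around each of the six centres $(u_a,v_j)$. So each centre is in the convex hull of the intersection of $E_s$ with the vertical line through it, or with the horizontal one. Otherwise $E_s$ would miss two closed half-lines bounding a quadrant.

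There are only five lines. So, for one of them, the convex hull of its intersection with $E_s$ contains two centres. By the product Ramsey theorem, the line and the two centres are the same for all $s$ in a large subblock.

Suppose the line is vertical, with abscissa $u$. By Lemma 2.1(d), the points of $C_s$ with $\varphi_1=u$ lie in a continuum on which $\varphi_1=u$ and $\varphi'$ is within $\frac14$ of $s$. On it, $\varphi_1\circ g$ assumes every value in $[v_1,v_2]$. Thus $\varphi_2,\dots,\varphi_r,\varphi_1\circ g$ have a large grid in $\{\varphi_1=u\}$. This contradicts Lemma 2.2(b), applied to a fixed bounded neighbourhood of $1$.

If the line is horizontal, apply the same argument to $gC_s$ and $g^{-1}$, with $\frac38$ in place of $\frac14$. ∎

The next lemma is the main step.

**Lemma 2.4.** *For every level $s^0$, we have $\varphi_1(gx_{(t_1,s^0)})=\varphi_1(gx)$ for all $g$ close enough to $1$.*

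*Proof.* Assume not, so that $r\geq2$. The set $P=\{w\in G\mid D(ew,e)\leq1\}$ is bounded. Let $n$ be given by Proposition 1.7(b) for the functions $f_{1,q}\circ w$, $w\in P$, and the thresholds $\frac13,\frac23$. We may assume that $n$ is at least the number $N$ of Lemma 2.3.

Fix a sufficiently large finite cube $\Lambda$ of levels centred at $t'$, and a box $Q$ containing the $1$-neighbourhood of $[t_1-2,t_1+2]\times\Lambda$. Choose a counterexample $g$ so close to $1$ that

- $D(eg^{\pm1},e)\leq1/n$,
- on $A=K\cap\varphi^{-1}(Q)$, the maps $g^{\pm1}$ change $\varphi$ by less than $\frac18$ and $\lambda$ by less than $\frac1{4n}$,
- $(*)$ holds for $g^{\pm1}$ and $Q$, and Lemma 2.3 holds for $g$ and $A$.

Put $u=t_1$. Choose an irrational $v$ strictly between $\varphi_1(gx_{(u,s^0)})$ and $\varphi_1(gx_{(u,t')})$, and different from all $\varphi_1(gx_{(u,s)})$, $s\in\Lambda$. Define
$$\varepsilon(s)={\rm sign}\big(\varphi_1(gx_{(u,s)})-v\big),\qquad\varepsilon'(s)={\rm sign}\big(\varphi_1(g^{-1}x_{(v,s)})-u\big).$$
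As $\Lambda$ is large, repeated use of the product Ramsey theorem gives $n$-element sets $S_j^-$ and $S_j^+$, lying respectively below and above the $j$th coordinates of $s^0$ and $t'$, such that $\varepsilon$ and $\varepsilon'$ are constant on each of the $2^{r-1}$ *corners* $S_2^\pm\times\dots\times S_r^\pm\subseteq\Lambda$.

On each corner, $\varepsilon'=-\varepsilon$. Indeed, if $\varepsilon<0$ and $\varepsilon'\leq0$, then the points $y_s=g^{-1}x_{(v,s)}$ and $z_s=x_{(u^*,s)}$ contradict Lemma 2.3 for an irrational $u^*$ slightly above $u$. If $\varepsilon>0$ and $\varepsilon'\geq0$, exchange their roles and take $u^*$ slightly below $u$.

Given $J\subseteq\{2,\dots,r\}$, call a sequence in $\Lambda$ a *chain* if it increases strictly in each coordinate in $J$ and is constant in the others.

**Claim.** *A non-empty $J$ can be chosen so that, for every non-constant $\omega\in\{\pm1\}^m$ with $m\leq n$, there are a chain $s^1,\dots,s^m$ and an index $k$ such that one of $\varepsilon,\varepsilon'$ equals $\omega_k$ at $s^k$ and $-\omega_k$ at the other terms.*

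If $\varepsilon$ differs on two corners, it differs on two corners that differ in a single factor $j$. Take $J=\{j\}$ and $k=1$, with $s^1$ in the lower corner and the other terms in the upper one. One of $\varepsilon$ and $\varepsilon'=-\varepsilon$ then works.

Otherwise, $\varepsilon$ has one value on all corners and the opposite value at some $s\in\{s^0,t'\}$. Take $J=\{2,\dots,r\}$ and $k$ with $\omega_k=\varepsilon(s)$. Let $s^k=s$, and place the earlier terms in the lowest corner and the later terms in the highest. This proves the claim.

Let $y_1,\dots,y_n$ be the points $x_{(u,s)}$ along a fixed chain of length $n$, and let $\omega\in\{\pm1\}^n$. We shall sort these points according to $\omega$ by applying successive elements of $G$, each of which *settles* one index. The current images of the points will satisfy the following.

- In the coordinate $\varphi_1$, the settled points with $\omega_a=-1$ lie below all unsettled points, and those with $\omega_a=1$ lie above them.
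- For $j\in J$, the coordinate $\varphi_j$ increases strictly along the unsettled points.
- After $l$ steps, $\lambda\leq l/4n$ at all the points.

Suppose $\omega$ is not constant on the unsettled indices, and apply the claim to its restriction to them. Let $(h,u',v')$ be $(g,u,v)$ or $(g^{-1},v,u)$, according to whether $\varepsilon$ or $\varepsilon'$ is used.

Every non-decreasing function on a finite subset of $\mathbb R$ is a limit of elements of ${\rm Aut}(\mathbb Q,<)$. So some $\beta\in B$ moves all the points into $A$, brings the $\varphi$-values of the unsettled points as close as we like to the respective $(u',s^a)$, and brings the $\varphi_1$-value of each settled point close to $u'+\omega_a$.

Now apply $h$. By $(*)$, the point selected by the claim lands on the side of $v'$ prescribed by $\omega$, and the other unsettled points land on the opposite side. Declare it settled. Since $h$ changes $\varphi$ by less than $\frac18$ and $\lambda$ by less than $\frac1{4n}$, the three conditions persist.

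After fewer than $n$ steps, $\omega$ is constant on the unsettled indices. The product $w$ of the elements used belongs to $P$, because $B$ fixes $e$. It satisfies $\varphi_1(wy_a)<\varphi_1(wy_b)$ whenever $\omega_a<\omega_b$. So some $f_{1,q}\circ w$ is above $\frac23$ at the $y_a$ with $\omega_a=-1$ and below $\frac13$ at the others. As $\omega$ was arbitrary, this contradicts the choice of $n$. ∎

### 2.3. Invariant coordinates

**Proposition 2.5.** *For a suitable choice of $t$, there are neighbourhoods $U$ of $x=x_t$ and $W$ of $1$, and a continuous map $\psi\colon U\to\mathbb R^r$ with $\psi(x)=0$, such that*
$$\psi_i(y)\leq\psi_i(z)\iff\psi_i(gy)\leq\psi_i(gz)$$
*for all $i$, $g\in W$ and $y,z\in U\cap g^{-1}U$. Moreover, $\varphi_i=\mu_i\circ\psi_i$ for a non-decreasing function $\mu_i$ with $\mu_i^{-1}(t_i)=\{0\}$.*

*Proof.* First, for $g$ near $1$ and $y,z$ near $x$, we cannot have both $\varphi_1(y)<\varphi_1(z)$ and $\varphi_1(gy)>\varphi_1(gz)$. Indeed, by Effros' theorem, $y=hx$ and $z=kx$ with $h,k$ near $1$. Fix an $N$-block $S$ in advance and apply Lemma 2.4 to $h,k,gh,gk$. The points $y_s=hx_{(t_1,s)}$ and $z_s=kx_{(t_1,s)}$ have the same values of $\varphi_1$ and $\varphi_1\circ g$ as $y$ and $z$, contradicting Lemma 2.3. The same holds for every $\varphi_i$.

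So there are $U_0\ni x$ and $W_0\ni1$ open such that the functions $\varphi_i\circ g$, $g\in W_0$, are uniformly bounded on $U_0$ and no two of them order a pair of its points oppositely. Let $(g_n)$ be dense in $W_0$ and put $\psi_i=\sum_n2^{-n}\varphi_i\circ g_n$. Then
$$\psi_i(y)\leq\psi_i(z)\iff\varphi_i(gy)\leq\varphi_i(gz)\text{ for all }g\in W_0.$$
In particular, $\varphi_i=\mu_i\circ\psi_i$ with $\mu_i$ non-decreasing.

Take a symmetric open $W\ni1$ with $W^2\subseteq W_0$, and define $\psi_i'$ in the same way from $W$. Let $U\subseteq U_0\cap Wx$ be a connected open neighbourhood of $x$. The functions $\psi_i$ and $\psi_i'$ induce the same preorder on $U$. Otherwise $\psi_i'$ would be constant on a non-empty open set $O=\{y\in U\mid a<\psi_i(y)<b\}$. Choosing $g\in W$ with $x\in gO$, we would find that $\varphi_i$ is constant near $x$, contrary to Lemma 2.1(c).

For $g\in W$, the inequality $\psi_i(y)\leq\psi_i(z)$ implies $\psi_i'(gy)\leq\psi_i'(gz)$, and the stated equivalence follows. Finally, only countably many fibres of $\mu_i$ are non-degenerate. So we may move $t$ slightly, and subtract a constant from $\psi$, to obtain the remaining conditions. ∎

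For each $i$, the formula $g\cdot\psi_i(y)=\psi_i(gy)$ now defines a continuous local action of $G$, by increasing maps, on a neighbourhood of $0\in\mathbb R$. We need two of its properties.

First, the maps $g\mapsto g\cdot s$ are open. For $s=0$, this follows from Effros' theorem, since $\psi_i$ assumes both signs on every connected neighbourhood of $x$. For nearby $s$, it follows by conjugation.

Secondly, there is a collapsing property.

$(**)$ *Every neighbourhood of $1$ contains a $D$-Cauchy sequence whose limit $p$ maps a neighbourhood of $0$ to $0$.*

To see this, take an order embedding of $\mathbb Q$ into itself which is the identity outside a short interval around $t_i$, preserves the two sides of $t_i$, and omits a smaller interval around $t_i$. Approximate it pointwise by automorphisms $\beta_n^{-1}$ supported in the short interval. Then $(\beta_n)$ is right Cauchy in the $i$th factor of $B$, hence in $G$, and converges to $t_i$ on the omitted interval. Since $\mu_i^{-1}(t_i)=\{0\}$, this gives $(**)$.

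## 3. Global structure

### 3.1. Construction of the one-manifold

Fix $i\leq r$ and its local action. For $s$ near $0$, let $\iota_i(s)$ be the germ at $1$ of the set $\{g\mid g\cdot s=s\}$. The group $G$ acts on germs of subsets at $1$ by conjugation, and $\iota_i(g\cdot s)=g\iota_i(s)g^{-1}$ for $g$ near $1$.

**Lemma 3.1.** *We have $\iota_i(s)\neq\iota_i(0)$ for all $s\neq0$ close enough to $0$.*

*Proof.* Rescale so that the properties of the local action hold on $[-5,5]$, and let
$$E=\{(s,s')\in(-4,4)^2\mid\iota_i(s)=\iota_i(s')\}.$$
If $(s,s')\in E$ and $V\ni1$ is a small open set, then $g\cdot s=h\cdot s$ is equivalent to $g\cdot s'=h\cdot s'$ for $g,h\in V$. So $V\cdot(s,s')\subseteq E$ is the graph of a homeomorphism between neighbourhoods of $s$ and $s'$.

These sets form a basis for a Hausdorff topology on $E$ in which both projections are local homeomorphisms. A locally injective continuous real function on an arc is injective. So the components of $E$, which we call *curves*, are pairwise disjoint graphs of homeomorphisms between open intervals. The diagonal is one of them.

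The local action maps the part of a curve inside $(-3,3)^2$ into a curve, and into the same curve if the acting element is close enough to $1$. Since arbitrarily small elements move any given point in either direction, no curve has an endpoint in $(-3,3)^2$.

Suppose the lemma fails, and let $s_n\to0$ witness this. Choose $g_n\to1$ with $g_n\cdot s_n=0$. The points $g_n\cdot0$ are witnesses on the opposite side of $0$. So there are witnesses arbitrarily close to $0$ on both sides.

Let $p=\lim\beta_n$ be given by $(**)$, so close to the identity that $c=\min p^{-1}(0)$ lies in $(-1,0)$. Take a curve $\gamma$ through a point $(0,\epsilon)$ with $\epsilon>0$ and $p(\epsilon)=0$. It cannot cross the diagonal, so it is increasing, lies above the diagonal and is defined on $[-2,0]$.

Choose $s<c$ close to $c$ with $\gamma(s)>c$. Then $p(s)<0$, and the images under $\beta_n$ of the graph of $\gamma|_{[s,0]}$ are arcs of curves converging to the horizontal segment $[p(s),0]\times\{0\}$. There is a curve $\gamma'$ through an interior point of this segment. Being strictly monotone, it meets these arcs for all large $n$, and hence contains them. It is then constant on an interval, which is absurd. ∎

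Put $\sigma_i=\iota_i(0)$. By the lemma, the stabiliser $G_{\sigma_i}$ agrees near $1$ with $\{g\mid g\cdot0=0\}$. It is therefore locally closed, hence closed, and $gG_{\sigma_i}\mapsto g\cdot0$ is a homeomorphism near the base point. Thus $G/G_{\sigma_i}$ is a $1$-manifold, with $\iota_i$ as a chart around $\sigma_i$.

Let $Y$ be the topological sum of the distinct orbits among $G\sigma_1,\dots,G\sigma_r$, and let $\pi\colon G\to{\rm Homeo}(Y)$ be the resulting continuous homomorphism. If $r=0$, let $Y=\emptyset$ and let $x\in M$ be arbitrary. By construction, the following hold.

- All orbit maps $G\to Y$ are open.
- The stabilisers of distinct points of $Y$ have distinct germs at $1$.
- For every $z\in Y$, each neighbourhood of $1$ contains a Cauchy sequence whose limit is constant near $z$.

The points $\sigma_1,\dots,\sigma_r$ are distinct, since arbitrarily small elements of the $i$th factor of $B$ move $\sigma_i$ and fix the others.

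### 3.2. Multiple transitivity

**Proposition 3.2.** *For distinct $z_1,\dots,z_n\in Y$, the map $g\mapsto(gz_1,\dots,gz_n)$ from $G$ to $Y^n$ is open.*

*Proof.* Assume this for tuples of length at most $n$, where $n\geq1$, and let $z=(z_0,\dots,z_n)$ consist of distinct points.

**Claim.** *Arbitrarily close to $1$ there are elements fixing $z_1,\dots,z_n$ and moving $z_0$.*

If not, the formula $F(gz_1,\dots,gz_n)=gz_0$, for $g$ near $1$, defines a continuous function on a product of open intervals $J_k\ni z_k$. On a smaller such product, it commutes with all $g$ near $1$. Apply the induction hypothesis to $z$ with $z_k$ omitted. It shows that $F$ is open, and hence strictly monotone, as a function of its $k$th variable.

If $n=1$, the stabilisers of $z_0$ and $z_1$ then have the same germ, which is impossible. If $n\geq2$, take $p\in\widehat G$ near $1$ which is constant on a short open interval $J\ni z_1$. As $p$ commutes with $F$, it is locally constant, and thus constant, on the interval $F(J\times J_2\times\{(z_3,\dots,z_n)\})$. This contains the fixed interval $F(\{z_1\}\times J_2\times\{(z_3,\dots,z_n)\})$, which is impossible for $p$ close enough to $1$. The claim is proved, and it applies equally to every translate of $z$.

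By Effros' theorem, it suffices to show that $V^5z$ is somewhere dense for each small open $V\ni1$. Take $p\in\widehat G$ in the closure of $V$ which is constant near $z_0$. Choose it so close to $1$ that an endpoint $c$ of the corresponding maximal interval of constancy lies in $Vz_0$. Call a point *flat* if $p$ is constant near it.

Move $z$ by an element of $V$ so that $z_0=c$, which is not flat. If no other coordinate is flat, use an element given by the claim, or its inverse, to move $z_0$ to a flat point while fixing the others. In either case we obtain a tuple $(z',z'')\in V^2z$ in which the coordinates in $z'$ are flat, those in $z''$ are not, and both parts are non-empty.

For $g$ near $1$ we have $pgz'=pz'$. By induction, the tuples $gz''$ cover a neighbourhood of $z''$, whose image under $p$ contains a non-empty open set $O$. So $\{pz'\}\times O\subseteq\overline{V^4z}$. Finally, for $h$ near $1$, the tuples $hpz'$ cover an open set, again by induction, while all the sets $hO$ contain a common non-empty open set. Thus $\overline{V^5z}$ has interior. ∎

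### 3.3. The fibres

The stabiliser $G_x$ preserves $\{\sigma_1,\dots,\sigma_r\}$. For suppose $h\in G_x$ and $h\sigma_i$ is not in this set. For $g$ near $1$,
$$g\sigma_j=\iota_j\psi_j(gx),\qquad gh\sigma_i=h\,\iota_i\psi_i(h^{-1}gx).$$
By Proposition 3.2, the map $(\psi,\psi_i\circ h^{-1})$ sends neighbourhoods of $x$ onto neighbourhoods of $0\in\mathbb R^{r+1}$. Each $\mu_j$ assumes infinitely many values near $0$. So $\varphi_1,\dots,\varphi_r,\varphi_i\circ h^{-1}$ have $N$-grids for all $N$, contrary to Lemma 2.2.

We may therefore define
$$\Sigma\colon M\to[Y]^r,\qquad\Sigma(gx)=\{g\sigma_1,\dots,g\sigma_r\}.$$
This map is equivariant, continuous and open. The sets $\Sigma(y)$ cover $Y$ and $M$ is connected, so $Y$ has at most $r$ components.

From now on, a *fibre* means a fibre of $\Sigma$. Let $X$ be the fibre containing $x$, and $X^0$ the component of $x$ in $X$. If $r=0$, then $X=M$. Otherwise, $X$ agrees with $\varphi^{-1}(t)$ near $x$.

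**Lemma 3.3.** *Suppose $(g_n)$ is bounded, $y_n$ and $z_n$ converge to the same point of $M$, and $\Sigma(y_n)=\Sigma(z_n)$. Then $\rho(g_ny_n,g_nz_n)\to0$.*

*Proof.* By Effros' theorem, $y_n=k_nx$ with $(k_n)$ convergent. So it suffices to show that, for bounded $P$ and $f\in C(M^+)$, the restrictions to $X$ of the functions $f\circ g$, $g\in P$, are equicontinuous at $x$.

Let $V$ be a bounded symmetric neighbourhood of $1$ and $A$ a small compact neighbourhood of $x$ in $X$. Consider $\mathcal F=\{f\circ g|_A\mid g\in PV\}$. If two iterated limits $\lim_a\lim_bf_a(w_b)$ and $\lim_b\lim_af_a(w_b)$, with $f_a\in\mathcal F$ and $w_b\in A$, existed and differed, then passing to subsequences would give ladders of depth $1$ and all lengths with witnesses in $A$. This is excluded by Lemma 2.2(a), or by the definition of the rank if $r=0$.

By Grothendieck's criterion [9], $\mathcal F$ is thus relatively weakly compact in $C(A)$. By Namioka's joint continuity theorem [15], such a family is equicontinuous at a dense set of points of $A$. One of these is an interior point of the form $kx$ with $k\in V$. Since $k$ preserves $X$ and $g=(gk^{-1})k$, the result follows. ∎

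**Lemma 3.4.** *The fibres are locally connected.*

*Proof.* We may assume $r\geq1$. Let $C$ be a small compact connected neighbourhood of $x$ in $M$. Choose $\beta_n\in B_t$, supported in short intervals around the $t_i$, with $\beta_n\varphi(C)\to\{t\}$. These elements are uniformly close to $1$ and fix $x$.

By Lemma 3.3, there is a neighbourhood $A$ of $x$ in $X$ with $\beta_n^{-1}A\subseteq C$ for all $n$. A Hausdorff limit point of $(\beta_nC)$ is then a small continuum in $X$ containing $A$. So $x$, and by homogeneity every point of $X$, has arbitrarily small connected neighbourhoods in $X$. ∎

**Lemma 3.5.** *If $P$ is bounded, then $Px\cap X^0$ is relatively compact in $M$.*

*Proof.* Suppose $g_n\in P$, $g_nx\in X^0$ and $g_nx\to\infty$. Passing to a subsequence, take $h_n$ with $(h_n)$ and $(g_nh_n)$ Cauchy. The limit of $(h_n)$ fixes $\infty$, so we may assume that $h_n^{-1}x$ converges in $M$. Write $h_n^{-1}x=k_nx$ with $(k_n)$ convergent. Replacing $g_n$ by $g_nh_nk_n$, we may assume that $g_n\to a\in\widehat G$.

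Each $g_n$ preserves $X^0$. The relatively open set $O=\{y\in X^0\mid ay\neq\infty\}$ omits $x$, and contains $g_n^{-1}x$ for large $n$. So it has a boundary point $y$ in $X^0$.

As $ay=\infty$, we can choose $m_n\geq n$ such that $c_n=g_n^{-1}g_{m_n}$ satisfies $c_ny\to\infty$. For $z\in O$, both $g_nz$ and $g_{m_n}z$ tend to $az$ within $X$, so $c_nz\to z$ by Lemma 3.3. Hence $(c_n|_X)$ is not equicontinuous at $y$, contradicting the same lemma. ∎

### 3.4. Compactness

Call a bounded sequence $(g_n)$ *vertical* if $\pi(g_n)\to1$. Along a subsequence, the graphs of the $g_n$ converge in the Hausdorff metric to a closed relation $R\subseteq M^+\times M^+$, which we call a *limit relation*. Then $R^{-1}$ is a limit relation too.

A point $y\in M$ *avoids* a set $T\subseteq Y$ if $\Sigma(y)\cap T=\emptyset$. Since $\Sigma$ is open, the points avoiding a countable set are dense.

**Lemma 3.6.** *Let $R$ be a limit relation.*

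(a) *If $(y,z)\in R\cap M^2$, then $\Sigma(y)=\Sigma(z)$.*

(b) *There is a countable $T\subseteq Y$ such that $R(y)$ is a singleton whenever $y$ avoids $T$.*

(c) *For $y\in M$, either $R(y)\subseteq M$ or $R(y)=\{\infty\}$.*

*Proof.* Part (a) follows from equivariance. By Lemma 1.6, we may assume that $h_n\to b$ and $g_nh_n\to a$ in $\widehat G$, so that $R(y)=a(b^{-1}(y))$.

The map induced by $b$ on the finite graph $Y^+$ has connected fibres over $Y$. So the set $T$ of points of $Y$ with more than one preimage is countable. Suppose $y$ avoids $T$ and $bz=bz'=y$. Then $z,z'\in M$, and $b$ maps both $\Sigma(z)$ and $\Sigma(z')$ onto $\Sigma(y)$, whence $\Sigma(z)=\Sigma(z')$. Applying Lemma 3.3 to $h_n^{-1}$ and the points $h_nz,h_nz'$ gives $z=z'$. This proves (b).

For (c), note that $R(y)$ is a continuum. Suppose it contains both $\infty$ and some $z\in M$. Then the component of $z$ in $R(y)\cap M$ accumulates at $\infty$, and by (a) it lies in one component of a fibre. By Effros' theorem, $R(y)\cap M\subseteq Pz$ for some bounded $P$. After translating $z$ to $x$, this contradicts Lemma 3.5. ∎

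**Proposition 3.7.** *There is a neighbourhood $V_0$ of $1$ such that every sequence $(g_n)$ in $V_0$ with $\pi(g_n)\to1$ has a convergent subsequence in $G$.*

*Proof.* Choose $\eta>0$ such that $\{g\mid\rho(g,1)<(4r+1)\eta\}$ is bounded and some point is at distance more than $\eta$ from $\infty$. Let $V_0=\{g\mid\rho(g,1)<\eta\}$. We may assume that the graphs of the $g_n$ converge to $R$. Let $T$ be a countable set satisfying Lemma 3.6(b) for both $R$ and $R^{-1}$.

**Claim.** *$R(M)\subseteq M$ and $R^{-1}(M)\subseteq M$.*

The set $O=\{y\in M\mid R(y)\subseteq M\}$ is open and non-empty. Suppose it has a boundary point $y\in M$. Then $R(y)=\{\infty\}$, so for suitable $m_n\geq n$ the vertical sequence $g_n^{-1}g_{m_n}$ sends $y$ to $\infty$ in the limit. But it converges to the identity at each point of $O$ avoiding $T$. Any limit relation of this sequence thus contains both $(y,y)$ and $(y,\infty)$, contradicting Lemma 3.6(c). So $O=M$, and the claim follows by symmetry.

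Consider the symmetric relation $E=\{(z,z')\mid R(z)\cap R(z')\neq\emptyset\}$. It relates $\infty$ only to itself, preserves $\Sigma$, moves points by at most $2\eta$, and is trivial at every point avoiding $T$.

It suffices to show that $(g_n^{-1})$ is uniformly Cauchy. The same then holds for $(g_n)$ by symmetry, and $G$ is closed in ${\rm Homeo}(M)$. So suppose not. Then there are elements $c_n=g_{l_n}^{-1}g_{m_n}$, with $l_n,m_n\to\infty$, and points $y_n\to y$ such that $c_ny_n\to y'\neq y$. All limit points of the graphs of the $c_n$ lie in $E$. In particular, $y,y'\in M$ and $\Sigma(y)=\Sigma(y')$. Put $\epsilon=\rho(y,y')$ and enlarge $T$ to contain $\Sigma(y)$.

We shall spread this discontinuity over an open set. For countable $T'\subseteq Y$, the set of $k\in G$ with $kT\cap T'=\emptyset$ is comeagre. So we can choose $k_1,k_2,\ldots\in V_0$, with $\rho(k_j,1)<\epsilon/4$, such that the sets $k_jT$ are pairwise disjoint and the points $k_jy$ are dense in a non-empty open set $O'\subseteq M$. Define
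$$w_{N,n}=(k_1c_nk_1^{-1})\cdots(k_Nc_nk_N^{-1}).$$

Fix $N$ and let $n\to\infty$. Every limit point of the graphs lies in the composite of the relations $k_jEk_j^{-1}$. These preserve $\Sigma$, and the $j$th is trivial at points avoiding $k_jT$. We draw three conclusions.

- Each $\Sigma(z)$ meets at most $r$ of the sets $k_jT$. Hence $\limsup_n\rho(w_{N,n},1)\leq4r\eta$.
- We have $w_{N,n}z\to z$ whenever $z$ avoids $\bigcup_jk_jT$.
- For $j\leq N$, the distance from $(k_jy,k_jy')$ to the graph of $w_{N,n}$ tends to $0$. Indeed, pull $k_jy_n$ back through the factors applied before the $j$th, and note that all the other relations are trivial at $k_jy$ and $k_jy'$.

If $n(N)$ grows fast enough, $(w_{N,n(N)})_N$ is therefore vertical and has a limit relation $R'$ containing the diagonal and all the pairs $(k_jy,k_jy')$. As $R'$ is closed, $R'(z)$ has diameter at least $\epsilon/2$ for every $z\in O'$. This contradicts Lemma 3.6(b). ∎

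### 3.5. Proofs of the main results

Let $L=\ker\pi$. By Proposition 3.7, $L\cap V_0$ is relatively compact, so $L$ is locally compact.

**Lemma 3.8.** *The homomorphism $\pi$ is open.*

*Proof.* Let $V\ni1$ be open with $V^2\subseteq V_0$. By Proposition 3.7, there is a neighbourhood $O$ of $1$ in ${\rm Homeo}(Y)$ such that $\pi(V_0)\cap O\subseteq\pi(V)$. We may take $O$ to be open.

Any $h\in{\rm Homeo}(Y)$ close enough to $1$ is joined to $1$ by a path $(h_\tau)$ in $O$. Let $S\subseteq Y$ be a finite set whose complementary intervals are small in $Y^+$. If they are small enough, every homeomorphism agreeing with some $h_\tau$ on $S$ is as close to $h_\tau$ as we wish, and in particular lies in $O$.

By Proposition 3.2 and the connectedness of the path, there are $w_0=1,w_1,\dots,w_m\in G$ with $w_{j+1}\in Vw_j$, such that each $\pi(w_j)$ agrees on $S$ with some $h_\tau$, and $\pi(w_m)$ agrees on $S$ with $h$. Inductively,
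$$\pi(w_{j+1})\in\pi(V^2)\cap O\subseteq\pi(V).$$
Refining $S$, we get $h\in\overline{\pi(V)}$. So $\pi(V)$ is somewhere dense, and Effros' theorem applies to the translation action of $G$ on ${\rm Homeo}(Y)$. ∎

**Lemma 3.9.** *$L$ has open orbits on every fibre and is a Lie group.*

*Proof.* Take a symmetric open $V\ni1$ with $V^6\subseteq V_0$ and $Vx$ relatively compact in $M$. For a finite set $S\supseteq\Sigma(x)$, let $H_S$ be the group of orientation preserving homeomorphisms of $Y$ fixing $S$ pointwise. If $S$ is fine enough, then $H_S\subseteq\pi(V)$.

We first show that, for such $S$, any $g\in V$ with $\pi(g)\in H_S$ satisfies $gx\in Lx$. The group $H_S$ is a finite power of ${\rm Homeo}_+[0,1]$, in which every conjugacy class accumulates at $1$. So there are $k_n\in V\cap\pi^{-1}(H_S)$ with $\pi(k_ngk_n^{-1})\to1$. Along a subsequence,
$$k_ngk_n^{-1}\to\ell\in L,\qquad k_n^{-1}\ell k_n\to\ell'\in L,\qquad k_nx\to z\in X.$$
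The points $k_ngx$ and $\ell k_nx$ of $X$ both converge to $\ell z$. By Lemma 3.3, applied to $k_n^{-1}$, we get $gx=\ell'x$.

Now fix two such sets $S_1,S_2$ with $S_1\cap S_2=\Sigma(x)$. Any $h\in{\rm Homeo}(Y)$ close to $1$ and fixing $\Sigma(x)$ lies in $H_{S_1}H_{S_2}$, since some element of $H_{S_1}$ agrees with $h$ on $S_2$. Each point of $X$ near $x$ has the form $gx$ with $\pi(g)$ of this kind. As $L$ is normal, it follows that $Lx$ is a neighbourhood of $x$ in $X$. By conjugation, $L$ has open orbits on all fibres.

By Lemma 3.4, $X^0$ is open in $X$. So its stabiliser in $L$ is open and acts transitively on it. Let $N$ be the kernel of this action. By Theorem 1.1, the quotient by $N$ is a Lie group. Hence there is an open set $O\supseteq N$ in $L$ such that every subgroup contained in $O$ lies in $N$.

Let $C\subseteq O$ be a compact subgroup. The set
$$A=\{g\in G\mid g^{-1}Cg\subseteq N\}=\{g\in G\mid g^{-1}Cg\subseteq O\}$$
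is closed, open and contains $1$. Since $G_x$ normalises $N$, we have $AG_x=A$. So $Ax$ is open and closed in $M$, and thus equals $M$. But $C$ fixes every point of $Ax$, so $C$ is trivial.

Therefore $L$ is locally compact and has no small subgroups. By the Gleason–Yamabe theorem [14], it is a Lie group. ∎

*Proof of Theorem 1.2.* We have proved (1)⇒(2) and constructed $\Sigma$.

Assume (2) and put $L=\ker\pi$. The group ${\rm Homeo}_+[0,1]$ is Roelcke precompact [17]. Hence so is ${\rm Homeo}(Y)$, which is the product of a compact set and a finite power of that group.

Choose a symmetric open $V\ni1$ such that $L\cap V^4$ lies in a compact set $C$. Given an open $W$ with $1\in W\subseteq V$, choose an open $W'$ with $1\in W'\subseteq W$ and $cW'c^{-1}\subseteq W$ for all $c\in C$. Choose also a finite $E$ with $C\subseteq WE$. As $\pi$ is open, there is a finite $F\subseteq V$ with $\pi(V)\subseteq\pi(W'FW')$. So
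$$V\subseteq CW'FW'\subseteq W^2EFW.$$
This proves (1). If $L$ is compact, we may take $V=G$, so $G$ is Roelcke precompact.

Finally, suppose $G$ is Roelcke precompact. We use the following observation. Let $N$ be a closed, normal, locally compact subgroup of a Roelcke precompact group $H$. Suppose there is an open $V\ni1$ such that $\bigcup_{v\in V}vCv^{-1}$ is relatively compact for every compact $C\subseteq N$. Then $N$ is compact.

Indeed, we may assume that $V$ is symmetric and $N\cap V^4$ is relatively compact. Write $H=VFV$ with $F$ finite. Every element of $N$ is then conjugate, by an element of $V$, into the relatively compact set $N\cap FV^2$.

Let $L^\circ$ be the identity component of $L$. The group $G/L^\circ$ is locally isomorphic to ${\rm Homeo}(Y)$. So it has a connected neighbourhood of $1$, which centralises the discrete normal subgroup $L/L^\circ$. By the observation, $L/L^\circ$ is finite. Hence $L$ is generated by a compact symmetric neighbourhood $C_0$ of $1$. For small $V$, the $V$-conjugates of $C_0$ lie in a compact set, and the same then holds for each power of $C_0$. So the observation applies again, and $L$ is compact. ∎

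*Proof of Corollary 1.3.* In both cases it suffices to show that $r=0$.

(1) Suppose $r\geq1$. The relation $\Sigma(y)\cap\Sigma(z)\neq\emptyset$ is $G$-invariant, and it fails for some pair because $\Sigma$ is open. It also holds for some pair of distinct points. For $r\geq2$ this follows from openness, and for $r=1$ from the fact that $M$ does not inject continuously into a $1$-manifold. So $G$ is not $2$-transitive.

(2) Let $M$ be any compact connected manifold on which $G$ acts as in the statement. Then $\Sigma(M)$ is a compact component of $[Y]^r$. This forces $Y$ to consist of $r$ circles, each containing one point of every $\Sigma(y)$.

Let $H\leq G$ be the preimage under $\pi$ of the group $\mathbb T^r$ of rotations. It is an extension of $\mathbb T^r$ by $L$, hence a Lie group. By Lemma 3.9 its orbits are open, so it is transitive on $M$. Thus $\Sigma\colon M\to\mathbb T^r$ is a fibre bundle whose fibre is a compact manifold. The image of $\pi_1(M)$ therefore has finite index in $\mathbb Z^r$, and $r$ is at most the first Betti number of $M$. ∎

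*Proof of Corollary 1.4.* The closure $G$ of the image of the group in ${\rm Homeo}(M)$ is Roelcke precompact. If $\dim M\geq2$ and the action is $2$-transitive, then $r=0$ as above, so $G$ is compact. It then preserves a compatible metric, which contradicts $2$-transitivity. If $M$ is compact, the group $H$ of the preceding proof is a compact Lie group acting transitively on $M$. ∎
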